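\documentclass[12pt]{amsart}
\usepackage{amssymb, fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\R{{\mathbb{R}}}
\def\N{{\mathbb{N}}}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\D{{\mathbb{D}}}
\def\T{{\mathbb{T}}}
\def\cD{{\mathcal{D}}}
\def\cE{{\mathcal{E}}}
\def\cK{{\mathcal{K}}}
\def\cL{{\mathcal{L}}}
\def\cV{{\mathcal{V}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Herm}{Herm}

\begin{document}
\title[Projective Modules over Simple Nuclear C*-Algebras]{The Monoids of Projective Modules over Simple Nuclear Stably Finite C*-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

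\begin{abstract}
We prove that every countable, conical, simple, stably finite monoid is the monoid of finitely generated projective modules over a simple, separable, nuclear C*-algebra. It follows that every countable simple ordered abelian group is the $K_0$-group of such an algebra, and that the number of stably free modules of each rank can be prescribed freely. We use this to find all values of the general stable rank in this class.
\end{abstract}

\maketitle

The finitely generated projective modules over a unital C*-algebra $A$ form a commutative monoid $V(A)$ under direct sum. Its Grothendieck group is $K_0(A)$, and nonstable K-theory studies what is lost in passing from the monoid to the group. One measure of the loss is Rieffel's \emph{general stable rank} $gsr(A)$ \cite{rieffel}, which locates the last rank in which a stably free module fails to be free. Nica \cite{nica} and Vaidyanathan \cite{vaid} developed rules for estimating this rank, and computed it for spheres and tori. Behind these computations lies a more basic question: which monoids occur as $V(A)$? \\

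For rings, the answer is due to Bergman and Dicks \cite{bergman, bergmandicks}: every conical monoid with an order unit occurs. Their rings are built from free products, whose C*-algebraic analogues are in general not nuclear. For simple nuclear C*-algebras, much less is known. If $A$ is stably finite and absorbs the Jiang--Su algebra, then $V(A)$ is the positive cone of a weakly unperforated group \cite{rordamz}, and Elliott \cite{elliott} realized all such simple groups. Villadsen used Euler classes to construct simple algebras with perforation \cite{villadsen1} and with higher stable rank \cite{villadsen2}. Elliott and Villadsen \cite{ev} realized the cones $\{0,n,n+1,\ldots\}$, and Toms \cite{toms1, toms2} obtained further cones in $\Z$ and in subgroups of $\mathbb{Q}$. Very recently, An, Gong and Liu found simple nuclear stably finite algebras of real rank zero with perforation \cite{agl1}, and others with projections $e\not\sim f$ such that $e\oplus e\sim e\oplus f\sim f\oplus f$ \cite{agl2}. Each of these constructions is designed to produce a particular phenomenon. \\

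This paper answers the question completely for simple, nuclear, stably finite C*-algebras. Write $x\leq y$ in a monoid $S$ if $x+z=y$ for some $z$. We call $S$ \emph{conical} if $x+y=0$ implies $x=y=0$, \emph{stably finite} if $x+y=x$ implies $y=0$, and \emph{simple} if, for all non-zero $x$ and $y$, there is an $n$ with $x\leq ny$.

\begin{thm}\label{thm:main}
Let $S$ be a commutative monoid and $0\neq e\in S$. There is a simple, separable, unital, nuclear, stably finite C*-algebra $A$ with
\[
(V(A),[1_A])\cong (S,e)
\]
if and only if $S$ is countable, conical, simple and stably finite. One may take $A$ to be an inductive limit of residually finite dimensional type I C*-algebras, so that it satisfies the UCT.
\end{thm}

For cancellative monoids, this determines the range of ordered $K_0$, with no restriction on perforation or torsion.

\begin{thm}\label{thm:k0}
Every countable simple ordered abelian group with order unit is isomorphic to $(K_0(A),K_0(A)^+,[1_A])$ for some simple, separable, unital, nuclear, stably finite C*-algebra $A$ with cancellation of projections.
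\end{thm}

The main difficulty, however, is to control the failure of cancellation, which stable invariants such as Chern classes do not see. Let $Lg_m(A)$ be the set of left unimodular vectors in $A^m$. Recall that $gsr(A)$ is the least $n\geq 1$ such that $GL_m(A)$ acts transitively on $Lg_m(A)$ for all $m\geq n$.

\begin{thm}\label{thm:gsr}
Let $\kappa_2,\kappa_3,\ldots$ be any sequence in $\{1,2,\ldots,\aleph_0\}$. There is a simple, separable, unital, nuclear, stably finite C*-algebra $A$ such that $GL_m(A)$ has exactly $\kappa_m$ orbits on $Lg_m(A)$, for every $m\geq 2$. In particular, the values of $gsr$ on this class of algebras are precisely $1,3,4,5,\ldots,+\infty$.
\end{thm}

The proof imposes one relation $P\sim Q$ at a time, while maintaining a homomorphism $V(A)\to S$. In Section \ref{sec:defect} we adjoin an isomorphism $P\to Q$ freely, and attach a \emph{defect} in $S$ to every left invertible matrix over the resulting algebra $B$. This is an analytic version of part of Bergman's argument. It uses Higman's linearization \cite{higman} and a separation argument of a kind familiar from robust control (see \cite{bgm}). The order on $K_0$ of full free products was studied earlier in \cite{rv}. \\

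Since $B$ need not be nuclear, we keep only what is visible to its matrix states of a fixed size $N$. This gives a type I algebra with many unwanted projections. The central step, in Section \ref{sec:frames}, is an equivariant degree argument showing that each of these, up to a size determined by $N$, still has a single well-defined defect, and that this defect is additive. Larger projections are handled by a stable range property of $S$. The construction is carried out in Section \ref{sec:limit}. It borrows from Villadsen the idea of twisting point evaluations to preserve an obstruction, and from \cite{ev} the use of boundary conditions to cut down $K_0$. The use of a fixed point argument to obstruct sections of a field of Hilbert spaces goes back to Dixmier and Douady \cite{dd}.

\section{Preliminaries}

\subsection{Monoids and Cones}
Throughout, $S$ is a non-zero, countable, conical, simple, stably finite monoid, $G$ is its Grothendieck group, and $[x]\in G$ is the class of $x\in S$. Put
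\[
G^{++}=\{g\in G: ng=[x]\text{ for some } n\geq 1 \text{ and } 0\neq x\in S\}.
\]
This set is closed under addition and under adding torsion elements. It does not contain $0$, since $S$ is stably finite. By simplicity, if $g\in G^{++}$ and $g'\in G$, then $ng+g'$ is the class of a non-zero element of $S$ for all large $n$. \\

Let $\Gamma$ be a finitely generated abelian group and $\Lambda\subset\Hom(\Gamma,\Z)$ a finite set. The cone
\[
C(\Lambda)=\{x\in\Gamma:\lambda(x)\geq 0\text{ for all }\lambda\in\Lambda\}
\]
is a finitely generated monoid by Gordan's lemma. We say that $\Lambda$ \emph{controls} a homomorphism $h:\Gamma\to G$ if $h(x)\in G^{++}$ for every $x\in C(\Lambda)$ of infinite order.

\begin{lemma}\label{lem:stable}
Suppose $\Lambda$ controls $h$, and let $S_0\subset S$ be a finitely generated submonoid. There are a finitely generated submonoid $S_1\supset S_0$ and a finite set $E\subset C(\Lambda)$ such that, for each $x\in C(\Lambda)\setminus E$, exactly one element of $S_1$ has class $h(x)$.
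\end{lemma}
\begin{proof}
The cone is generated by the finite torsion subgroup of $\Gamma$ and elements $x_1,\ldots,x_s$ of infinite order. Choose $d\geq 1$ such that each $dh(x_i)$ lies in $[S]$. Then choose a multiple $d'$ of $d$ such that $h(y+d'x_i)\in[S]$ for all $i$ and all $y=t+\sum_j\epsilon_jx_j$ with $t$ torsion and $0\leq\epsilon_j<d$. Let $S_1$ be generated by $S_0$ and lifts of these finitely many classes. Then $h(t+\sum n_ix_i)\in[S_1]$ as soon as some $n_i\geq d'$. This gives existence outside a finite set.

Let $m:\N^p\to S_1$ be a surjection sending the basis vectors to non-zero elements. By Gordan's lemma, the monoid of pairs $(a,b)$ with $[m(a)]=[m(b)]$ has finitely many generators $(a_l,b_l)$. Choose $z_l\in S$ with $m(a_l)+z_l=m(b_l)+z_l$. By simplicity, $m(w)\geq z_l$ for all $l$ whenever the word $w\in\N^p$ is long enough, and then $m(a_l+w)=m(b_l+w)$. Two words of the same class are joined by a chain of replacements $a_l+w\to b_l+w$. Hence, outside the finitely many classes of short words, an element of $S_1$ is determined by its class.

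It remains to see that $h$ has finite fibres on $C(\Lambda)$. By Dickson's lemma, an infinite fibre would contain elements $x$ and $x+y$, with $y$ a non-empty sum of the $x_i$. Then $0=h(y)\in G^{++}$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:cones}
Suppose $\Lambda$ controls $h$.
\begin{enumerate}
\item If $g\in\ker h$ has infinite order, then the numbers $\lambda(g)$, $\lambda\in\Lambda$, take both signs. The induced map $\Gamma/\Z g\to G$ is controlled by finitely many sums of elements of $\Lambda$, each vanishing on $g$.
\item Let $e\in\Gamma$ have infinite order and satisfy $\lambda(e)\geq1$ for all $\lambda\in\Lambda$. Let $\rho\in\Hom(\Gamma,\Z)$ satisfy $\rho(e)\geq0$. Then $\{\rho\}\cup\{J\lambda+\rho:\lambda\in\Lambda\}$ controls $h$ for all large $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Neither $g$ nor $-g$ lies in $C(\Lambda)$, which is the first claim. Take those $\lambda\in\Lambda$ that vanish on $g$, together with the functionals $\lambda(g)\lambda'-\lambda'(g)\lambda$ for $\lambda(g)>0>\lambda'(g)$. If all of these are non-negative at $x$, there is a rational $t$ with $\lambda(x)+t\lambda(g)\geq 0$ for all $\lambda\in\Lambda$. So $nx+n'g\in C(\Lambda)$ for some integers $n\geq1$ and $n'$. If $x$ has infinite order modulo $g$, it follows that $h(x)\in G^{++}$.

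(2) For large $J$ we have $Jh(y)-\rho(y)h(e)\in G^{++}$ for all $y\in C(\Lambda)$ of infinite order, since this need only be checked on generators. Let $x$ be an element of infinite order in the new cone. Then $y=Jx+\rho(x)e$ lies in $C(\Lambda)$. It has infinite order, because either $\rho(y)>0$ or $y=Jx$. Finally,
\[
J^2h(x)=\big(Jh(y)-\rho(y)h(e)\big)+\rho(e)\rho(x)h(e)\in G^{++}.\qedhere
\]
\end{proof}

\subsection{Degree Modulo Two}
Let a compact Lie group $K$ act linearly on real vector spaces $W$ and $W'$, with $\dim W=\dim W'+\dim K$. Let $O\subset W$ be an invariant open set on which the action is free. A continuous equivariant map $f:O\to W'$ is a section of the vector bundle $(O\times W')/K$ over the manifold $O/K$, and the rank of this bundle is the dimension of its base. If $f^{-1}(0)$ is compact, let $\deg(f,O)\in\Z/2$ be the intersection number of this section with the zero section. We use the following standard properties (see \cite[Chapter 5]{hirsch}).
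\begin{itemize}
\item If $\deg(f,O)\neq0$, then $f$ has a zero.
\item The degree is additive over disjoint invariant open sets covering $f^{-1}(0)$, and is multiplicative under products.
\item It is invariant under equivariant homotopies whose total zero set is compact.
\item If $W=W_0\oplus U$, $W'=W_0'\oplus U$, and the $U$-component of $f$ is the coordinate projection, then $f$ and its restriction $O\cap W_0\to W_0'$ have the same degree.
\end{itemize}

\subsection{Notational Conventions}
A projection \emph{over} a C*-algebra $A$ is a projection in some $M_n(A)$. We identify $V(A)$ with the monoid of Murray--von Neumann classes of such projections, and write $p^n$ for the direct sum of $n$ copies of $p$. Put $A(p,q)=qM_\infty(A)p$, and regard its elements as maps $p\to q$. Such a map $x$ is \emph{left invertible} if $x^*x$ is invertible in $A(p,p)$. In that case $\coker x=q-x(x^*x)^{-1}x^*$. We write $Lg_A(p,q)$ for the open set of left invertible maps. A \emph{unitary} $p\to q$ is a partial isometry from $p$ onto $q$. \\

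Homomorphisms, and maps intertwining them, are extended to matrices without change of notation. Finite dimensional representations are unital, and such a representation $\lambda$ defines a \emph{rank functional} $\lambda_*:K_0(A)\to\Z$. We abbreviate `residually finite dimensional' to RFD. For an RFD algebra, the vector states of finite dimensional representations form a convex norming set, so they are weak* dense in the state space. The same holds for its matrix algebras and their corners. We write $\Herm_n$ for the Hermitian $n\times n$ matrices, and $\cK(\cE)$, $\cL(\cE)$ for the compact and the adjointable operators on a Hilbert module $\cE$.

\section{Defects of Left Invertible Matrices}\label{sec:defect}

Let $D$ be a separable, unital, RFD C*-algebra and $r:V(D)\to S$ a homomorphism. Let $P_i,Q_i$ $(1\leq i\leq\nu)$ be non-zero projections over $D$ with $r(P_i)=r(Q_i)$. Call a finite dimensional representation $\pi$ \emph{balanced} if $\pi_*(P_i)=\pi_*(Q_i)$ for all $i$. We assume that every finite dimensional representation of $D$ is contained in a balanced one. \\

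Consider all balanced representations $\pi$, each with all choices of unitaries $\pi(P_i)\to\pi(Q_i)$. In the product of the corresponding matrix algebras, these choices define unitaries $v_i:P_i\to Q_i$. Let $B$ be the C*-algebra generated by $D$ and the entries of the $v_i$. It is separable and RFD, and contains $D$.

\begin{prop}\label{prop:defect}
There is a function $\ell$, defined on $Lg_B(p,q)$ for all projections $p,q$ over $D$ and taking values in $r(V(D))$, with the following properties.
\begin{enumerate}
\item $\ell$ is locally constant, and $\ell(x\oplus x')=\ell(x)+\ell(x')$.
\item If $x$ has entries in $D$, then $\ell(x)=r(\coker x)$.
\item $\ell(x'x)=\ell(x')+\ell(x)$. In particular, $\ell(x)=0$ if $x$ is invertible, and $\ell(x)+r(p)=r(q)$ for all $x\in Lg_B(p,q)$.
\end{enumerate}
\end{prop}
\begin{proof}
For $n=(n_1,\ldots,n_\nu)$, write $P^n=\bigoplus P_i^{n_i}$, and define $Q^n$ and $v:P^n\to Q^n$ similarly. A \emph{pencil} is a map $L\in D(p\oplus P^n\oplus Q^n,q)$. It defines $\widehat L\in B(p\oplus P^n,q)$ by $\widehat L(\xi,\eta)=L(\xi,\eta,v\eta)$. For $c=(c_i)\in\bigoplus\Herm_{n_i}$, put
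\[
J_c=0\oplus\bigoplus_i(c_i\otimes P_i)\oplus\bigoplus_i(-c_i\otimes Q_i).
\]
Call $c$ a \emph{certificate} for $L$ if $L^*L-J_c$ is positive and invertible.

\emph{Step 1: $\widehat L$ is left invertible if and only if $L$ has a certificate.} One direction holds because the form $J_c$ vanishes on the graph of $v$. Suppose there is no certificate. Separating the affine space $\{L^*L-J_c\}$ from the open cone of positive invertible elements, we get a state that vanishes on $L^*L$ and on every $J_c$. Approximate it by unit vectors $(\xi,\eta,\eta')$ in finite dimensional representations $\pi$. We may take $\pi$ balanced, with $\pi_*(P_i)\geq n_i$. Then $L(\xi,\eta,\eta')\to0$ and, for each $i$, the difference between the Gram matrices of the $n_i$-tuples $\eta_i$ and $\eta_i'$ tends to zero. By polar decomposition of these tuples, there are unitaries $v_i:\pi(P_i)\to\pi(Q_i)$ with $\|v\eta-\eta'\|\to0$. In the resulting representations of $B$, we have $\widehat L(\xi,\eta)\to 0$ and $\liminf\|(\xi,\eta)\|^2\geq1/2$. So $\widehat L$ is not left invertible.

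\emph{Step 2: The defect of a pencil.} Let $c$ be a certificate for $L$. Let $c_i^+$ and $c_i^-$ be the spectral projections of $c_i$ for $[0,\infty)$ and $(-\infty,0]$, and put
\[
z_c=p\oplus\bigoplus_i(c_i^+\otimes P_i)\oplus\bigoplus_i(c_i^-\otimes Q_i).
\]
Since $z_cJ_cz_c\geq0$, the map $Lz_c:z_c\to q$ is left invertible. Define
\[
\ell(L,c)=r(\coker Lz_c)+\sum_i\dim(\ker c_i)\,r(P_i).
\]
Fix a positive $\epsilon$ smaller than the moduli of the non-zero eigenvalues of $c$. For $(L',c')$ near $(L,c)$, define $z'$ like $z_{c'}$, but using the intervals $[-\epsilon,\infty)$ and $(-\infty,\epsilon]$. Then $z'$ is near $z_c$, so $\coker L'z'\sim\coker Lz_c$. Moreover,
\[
\coker L'z_{c'}\sim\coker L'z'\oplus(z'-z_{c'}).
\]
For each $i$, the projection $z'-z_{c'}$ contains $\dim\ker c_i-\dim\ker c_i'$ summands, each equivalent to $P_i$ or $Q_i$. Since $r(P_i)=r(Q_i)$, we get $\ell(L',c')=\ell(L,c)$.

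The certificates for $L$ form a convex set, so $\ell(L):=\ell(L,c)$ does not depend on $c$. It is locally constant in $L$ and additive under direct sums. It is unchanged when $L$ is multiplied on the left by a unitary over $D$.

\emph{Step 3: Linearization.} Let $x\in B(p,q)$ be a polynomial in $D$, the $v_i$ and the $v_i^*$. It has a \emph{realization}
\[
x=a+bV(1-dV)^{-1}e,
\]
where $a,b,d,e$ are matrices over $D$, the unitary $V:z\to z'$ is a direct sum of copies of the $v_i$ and $v_i^*$, and $dV$ is nilpotent. Indeed, for a monomial $a_0V_1a_1\cdots V_ka_k$, take $V=\bigoplus V_j$ and place $a_1,\ldots,a_{k-1}$ just above the diagonal of $d$. For a sum of monomials, take direct sums.

Write $z\oplus z'$ as $P^n\oplus Q^n$ by reordering the summands, and let $\iota,\iota'$ be the projections onto $z,z'$. For the pencil
\[
L=\begin{pmatrix}a&b\iota'\\-e&\iota-d\iota'\end{pmatrix},\qquad\text{the map $\widehat L$ is}\quad\begin{pmatrix}a&bV\\-e&1-dV\end{pmatrix}
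\]
up to a unitary on the right. The Schur complement of $1-dV$ in this matrix is $x$. So $\widehat L$ is left invertible exactly when $x$ is, and in that case we put $\ell(x)=\ell(L)$. Note that the pencil $\iota$ has defect $0$, as one sees from a diagonal certificate with entries $\pm1/2$.

Suppose we are given realizations of $x_0$ and $x_1$, and that $x_t=(1-t)x_0+tx_1$ is left invertible for $0\leq t\leq 1$. The data
\[
(1-t)a_0+ta_1,\quad\big((1-t)b_0,\ tb_1\big),\quad d_0\oplus d_1,\quad\binom{e_0}{e_1},\quad V_0\oplus V_1
\]
realize $x_t$, so the defect of the associated pencil is independent of $t$. At $t=0$ we may scale $d_1$ and $e_1$ to zero through realizations of $x_0$, arriving at the pencil $L_0\oplus\iota$. The same applies at $t=1$, so $\ell(L_0)=\ell(L_1)$. Thus $\ell(x)$ is independent of the realization, and is constant on the polynomials in any convex subset of $Lg_B(p,q)$. By density it extends to a locally constant function satisfying (1) and (2), and invariant under left multiplication by unitaries over $D$.

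For (3), let $R_t$ be the rotation of $q\oplus q$ through the angle $t$. The path $(x'\oplus1)R_t(x\oplus1)$, $0\leq t\leq\pi/2$, joins $x'x\oplus1$ to the product of a unitary over $D$ with $x\oplus x'$. This gives the formula. If $x$ is invertible, then $\ell(x)+\ell(x^{-1})=0$, so $\ell(x)=0$ by conicality. The last claim follows by composing $x$ with $0\to p$.
\end{proof}

Call a projection over $B$ \emph{induced} if it is equivalent to a projection over $D$. By (3), the functions $\ell$ and $r$ extend to induced projections, with the same properties.

\section{Defects of Frames}\label{sec:frames}

We keep the notation of the previous section, and fix a non-zero projection $u$ over $D$. The letter $y$ always denotes an induced projection.

\subsection{Frames}
Let $X_n$ be the set of positive functionals $\omega$ on $B(u^n,u^n)$ such that $\omega(c\otimes u)=\Tr c$ for all $c\in M_n(\C)$. It is convex, and is compact and metrizable in the weak* topology. The group $U(n)$ acts on $X_n$ by $(g\omega)(b)=\omega(g^*bg)$. It acts on rows $x\in B(u^n,y)$ and on scalar matrices $T\in M_{k,n}(\C)$ by right multiplication by $g^*$, and on $\Herm_n$ by $c\mapsto gcg^*$. The number $\omega(x^*x)$ is invariant. \\

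For $\omega\in X_n$ and $\omega'\in X_{n'}$, define $\omega\oplus\omega'\in X_{n+n'}$ by applying $\omega$ and $\omega'$ to the diagonal blocks and adding. Fix a state $\psi$ of $B(u,u)$. We also write $\psi$ for the invariant element $\psi\oplus\cdots\oplus\psi$ of any $X_n$.

\begin{defn}
A \emph{frame} of type $(k,y)$ and level $n$ is a continuous equivariant map
\[
s:X_n\times M_{k,n}(\C)\to\cV^n,
\]
where $\cV\subset B(u,y)$ is a finite dimensional subspace, such that $s$ is linear in the second variable, and $\omega(x^*x)>0$ whenever $x=s(\omega,T)$ with $T\neq0$.
\end{defn}

By compactness there is $\delta>0$ such that
\begin{equation}\label{eqn:delta}
\omega(x^*x)\geq\delta\Tr(T^*T)\quad\text{whenever } x=s(\omega,T).
\end{equation}
Each $w\in Lg_B(u^k,y)$ gives a \emph{constant} frame $s_w(\omega,T)=wT$. Frames of the same level have a direct sum, of type $(k'+k'',y'\oplus y'')$, given by
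\[
(s'\oplus s'')\left(\omega,\binom{T'}{T''}\right)=\binom{s'(\omega,T')}{s''(\omega,T'')}.
\]
Equivariance under $1\oplus(-1)$ shows that
\begin{equation}\label{eqn:block}
s(\omega\oplus\omega',(T,0))\quad\text{has the form}\quad(x,0).
\end{equation}
Taking $\omega'=\psi$, we may therefore restrict a frame to any lower level. We denote the restriction by the same letter. The aim of this section is to prove the following.

\begin{thm}\label{thm:frames}
To every frame $s$ of type $(k,y)$ and level $N\geq2k$, one can assign $\ell(s)\in r(V(D))$ such that:
\begin{enumerate}
\item $\ell(s)+k\,r(u)=r(y)$, and $\ell(s_w)=\ell(w)$;
\item $\ell(s)$ is invariant under homotopies of frames with values in a fixed finite dimensional space, and under composition with a unitary $y\to y_1$ over $B$;
\item $\ell(s'\oplus s'')=\ell(s')+\ell(s'')$ whenever $N\geq2(k'+k'')$.
\end{enumerate}
\end{thm}

\subsection{Counting Solutions}
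A \emph{test} on $\cV^n$ is a continuous equivariant map $x\mapsto(\omega(x),c(x))\in X_n\times\Herm_n$ such that
\begin{equation}\label{eqn:test}
c(x)\otimes u\leq x^*x\quad\text{and}\quad\omega(x)(x^*x)\leq\Tr c(x)+1.
\end{equation}
Tests form a convex set, and this set is not empty. Indeed, for fixed $x$, the Hahn--Banach theorem gives an $\omega\in X_n$ with
\[
\omega(x^*x)=\sup\{\Tr c: c\otimes u\leq x^*x\}.
\]
Choose $c$ nearly attaining the supremum, and subtract a small positive scalar from it. The pair $(\omega,c)$ then satisfies \eqref{eqn:test} on a neighbourhood of $x$. Now use a partition of unity, and average over $U(n)$. \\

Let $s$ be a frame of type $(k,y)$, restricted to level $k$. Choose a test on $\cV^k$, and consider the $U(k)$-equivariant map
\[
f:M_k(\C)\oplus\cV^k\to\cV^k\oplus\Herm_k,\qquad f(T,x)=\big(x-s(\omega(x),T),\ c(x)-1\big).
\]
The dimension of the source exceeds that of the target by $k^2=\dim U(k)$. At a zero of $f$, \eqref{eqn:delta} and \eqref{eqn:test} give $\delta\Tr(T^*T)\leq k+1$, so the zero set is compact. They also give $x^*x\geq1$. Hence, the zero set is covered by the disjoint open sets
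\[
O_\mu=\{(T,x):x\in Lg_B(u^k,y),\ \ell(x)=\mu\},\qquad\mu\in S,
\]
on which $U(k)$ acts freely. Define $d_\mu(s)=\deg(f,O_\mu)$. It vanishes for all but finitely many $\mu$. By the properties of the degree, it does not depend on the test or on $\cV$, and it is invariant under homotopies of $s$. For $k=0$, the definition means that $d_\mu(s)=1$ exactly when $\mu=r(y)$.

\begin{lemma}\label{lem:total}
We have $\sum_\mu d_\mu(s)=1$ in $\Z/2$.
\end{lemma}
\begin{proof}
Let $O$ be the set of pairs $(T,x)$ such that no non-zero $b\in\C^k$ satisfies both $Tb=0$ and $xb=0$. The action on $O$ is free, and the sum in question is $\deg(f,O)$. Replace $c(x)$ in the definition of $f$ by
\[
c_t=(1-t)c(x)+tT^*T,\qquad 0\leq t\leq1.
\]
If $Tb=0$ and $xb=0$, then $b^*c_tb\leq0$ by \eqref{eqn:test}. So all zeros lie in $O$. At a zero we also have
\[
k=\Tr c_t\geq\min\{\delta,1\}\Tr(T^*T)-1,
\]
so the total zero set is compact. For $t=1$ the second equation says that $T$ is unitary. We may then scale the term $s(\omega(x),T)$ to zero. The resulting map $(x,T^*T-1)$ vanishes, transversally, on a single orbit.
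\end{proof}

The next lemma shows both that only one $d_\mu(s)$ is non-zero, and that the corresponding $\mu$ is additive.

\begin{lemma}\label{lem:three}
Let $s'$ and $s''$ be frames of types $(k',y')$ and $(k'',y'')$, and of level at least $2k$, where $k=k'+k''$. If
\[
d_\mu(s'\oplus s'')=d_{\mu'}(s')=d_{\mu''}(s'')=1,
\]
then $\mu=\mu'+\mu''$.
\end{lemma}
\begin{proof}
Let $s'$ and $s''$ have coefficient spaces $\cV'$ and $\cV''$. We use the variables
\begin{align*}
T'&=(T_0',T_1)\in M_{k',k+k'}(\C), & x'&=(x_0',x_1)\in(\cV')^{k+k'},\\
T''&=(T_0'',T_2)\in M_{k'',k+k''}(\C), & x''&=(x_0'',x_2)\in(\cV'')^{k+k''},
\end{align*}
where each block with index $0$ has $k$ columns. Put $x_0=\binom{x_0'}{x_0''}\in B(u^k,y'\oplus y'')$. The three factors of $K=U(k)\times U(k')\times U(k'')$ act on the blocks with indices $0$, $1$ and $2$ respectively.

A \emph{joint test} is a continuous $K$-equivariant map sending $(x',x'')$ to
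\[
(\omega',\omega'',c_0,c_1,c_2)\in X_{k+k'}\times X_{k+k''}\times\Herm_k\times\Herm_{k'}\times\Herm_{k''},
\]
such that $c_i\otimes u\leq x_i^*x_i$ for $i=0,1,2$, and
\[
\omega'(x'^*x')+\omega''(x''^*x'')\leq\Tr c_0+\Tr c_1+\Tr c_2+3.
\]
Given a joint test, consider the equations
\begin{equation}\label{eqn:joint}
x'=s'(\omega',T'),\qquad x''=s''(\omega'',T''),\qquad c_0=1,\quad c_1=1,\quad c_2=1.
\end{equation}
As before, the solutions are bounded independently of the joint test, and $x_0,x_1,x_2$ are left invertible at each solution. Let $\Delta$ be the degree of this system on the open set where $x_0,x_1,x_2$ are left invertible with defects $\mu,\mu',\mu''$. Joint tests form a convex set, so $\Delta$ is the same for all of them. We make two choices.

For the first, take separate tests $(\omega_i,c_i)$ for the variables $x_i$, and put $\omega'=\omega_0\oplus\omega_1$ and $\omega''=\omega_0\oplus\omega_2$. Let $\omega_i^t=(1-t)\omega_i+t\psi$. Deform the first equation of \eqref{eqn:joint} through
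\[
x'=s'\big(\omega_0\oplus\omega_1^t,(T_0',0)\big)+s'\big(\omega_0^t\oplus\omega_1,(0,T_1)\big),\qquad0\leq t\leq1,
\]
and deform the second in the same way. By \eqref{eqn:block}, the two terms on the right are $(x_0',0)$ and $(0,x_1)$. So \eqref{eqn:delta} gives
\[
\omega_0(x_0'^*x_0')\geq\delta\Tr(T_0'^*T_0')\quad\text{and}\quad\omega_1(x_1^*x_1)\geq\delta\Tr(T_1^*T_1),
\]
with similar bounds for $T_0''$ and $T_2$. Hence, the solutions remain bounded. At $t=1$, the system is the product of the systems defining $d_\mu(s'\oplus s'')$, $d_{\mu'}(s')$ and $d_{\mu''}(s'')$. Therefore $\Delta=1$.

For the second choice, take a test $(\omega',c')$ on $(\cV')^{k+k'}$ and a test $(\omega'',c'')$ on $(\cV'')^{k+k''}$. Using the diagonal blocks of $c'$ and $c''$, put
\[
c_0=c'_{00}+c''_{00},\qquad c_1=c'_{11},\qquad c_2=c''_{22}.
\]
This is a joint test. Since $\Delta=1$, the system \eqref{eqn:joint} has a solution for which $x_0,x_1,x_2$ have defects $\mu,\mu',\mu''$. At this solution,
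\[
x=\begin{pmatrix}x_0'&x_1&0\\x_0''&0&x_2\end{pmatrix}\quad\text{satisfies}\quad x^*x\geq c\otimes u,\quad\text{where}\quad c=\begin{pmatrix}1&c'_{01}&c''_{02}\\c'_{10}&1&0\\c''_{20}&0&1\end{pmatrix}.
\]
The set of $j\in M_{2k,k}(\C)$ for which $j^*cj$ is positive definite is path connected. Indeed, it deformation retracts onto the set of injective linear maps from $\C^k$ into the positive spectral subspace of $c$. For each such $j$ the map $xj$ is left invertible, so $\ell(xj)$ is independent of $j$. Taking for $j$ the inclusions of the first $k$ and of the last $k$ coordinates, we obtain
\[
\mu=\ell(x_0)=\ell(x_1\oplus x_2)=\mu'+\mu''.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frames}]
By Lemma \ref{lem:total}, $d_\mu(s)=1$ for some $\mu$. By Lemma \ref{lem:three} with $s'=s$, $k''=0$ and $y''=0$, this $\mu$ is unique. Call it $\ell(s)$. Then (3) is Lemma \ref{lem:three}. Homotopy invariance was noted above, and a unitary $y\to y_1$ changes neither $x^*x$ nor $\ell(x)$. This gives (2).

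Since $\ell(s)=\ell(x)$ for some $x\in Lg_B(u^k,y)$, the first part of (1) follows from Proposition \ref{prop:defect}. If $s=s_w$, then $x=wT$ at every zero. Here $T$ is invertible because $x$ is left invertible, so $\ell(x)=\ell(w)$.
\end{proof}

\subsection{Hilbert Modules}\label{subsec:modules}
Fix $N\geq1$, and regard the row vectors $M_{1,N}(\C)$ as a Hilbert space. Let $\cD$ be the C*-algebra of continuous functions $d:X_N\to\mathrm{End}(M_{1,N}(\C))$ that are equivariant, in the sense that $d(g\omega)(tg^*)=(d(\omega)t)g^*$. It is separable and unital, and its irreducible representations have dimension at most $N$. \\

For $z=\sum b_\alpha\otimes d_\alpha$ in the algebraic tensor product $B(u,y)\odot\cD$, and a row vector $t$, put
\[
z(\omega,t)=\sum b_\alpha\,(d_\alpha(\omega)t)\in B(u^N,y).
\]
The formula
\[
\big\langle t,\langle z,z'\rangle(\omega)t'\big\rangle=\omega\big(z(\omega,t)^*z'(\omega,t')\big)
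\]
defines a $\cD$-valued semi-inner product. Let $\cE_y$ be the resulting countably generated Hilbert $\cD$-module. We have $\cE_{y\oplus y'}=\cE_y\oplus\cE_{y'}$, and elements of $B(y,y')$ act as adjointable maps $\cE_y\to\cE_{y'}$. The element $u\otimes1$ defines an isometry $\zeta:\cD\to\cE_u$. We write $\zeta^k:\cD^k\to\cE_{u^k}$ for its $k$-fold sum.

\begin{cor}\label{cor:modules}
For $2k\leq N$, every isometry $z:\cD^k\to\cE_y$ has a defect $\ell(z)\in r(V(D))$, with $\ell(z)+k\,r(u)=r(y)$. The defect is invariant under norm homotopy and under composition with unitaries $y\to y_1$ over $B$. It satisfies $\ell(w\zeta^k)=\ell(w)$ for isometries $w\in B(u^k,y)$, and $\ell(z'\oplus z'')=\ell(z')+\ell(z'')$ when $2(k'+k'')\leq N$.
\end{cor}
\begin{proof}
A map $\cD^k\to\cE_y$ is a $k$-tuple of elements of $\cE_y$. Suppose $z_1,\ldots,z_k\in B(u,y)\odot\cD$ have invertible Gram matrix. Then $s(\omega,T)=\sum_iz_i(\omega,T_i)$ is a frame, where $T_i$ is the $i$th row of $T$. Any two such tuples sufficiently close to a given isometry are joined by a segment of such tuples, so their frames have the same defect. Define $\ell(z)$ to be this common value. The stated properties follow from Theorem \ref{thm:frames}.
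\end{proof}

\begin{lemma}\label{lem:modules}
The algebra $\cK(\cE_y)$ is of type I, and $\cL(\cE_y)$ is RFD. If $B(u,u)$ has no non-zero representation of dimension at most $N$, then $W=(1-\zeta\zeta^*)\cE_u$ is a full $\cD$-module.
\end{lemma}
\begin{proof}
The algebra $\cK(\cE_y)$ is Morita equivalent to an ideal of $\cD$, so it is of type I.

Since $B$ is RFD, each $\omega\in X_N$ is a limit of functionals given by $N$-tuples $\xi$ in $uH$, where $H$ is a finite dimensional representation of $B$. The Gram matrices of these tuples tend to $1$, so we may take the tuples to be orthonormal. Such functionals are therefore dense in $X_N$. For each of them, the map $z\otimes t\mapsto z(\omega,t)\xi$ embeds the localization of $\cE_y$ at $\omega$ isometrically in $yH$. These finite dimensional localizations separate the elements of $\cL(\cE_y)$.

Finally, let $\pi$ be an irreducible representation of $\cD$ on $H_\pi$. The space $\cE_u\otimes_\pi H_\pi$ carries a non-zero representation of $B(u,u)$, so its dimension exceeds $N$. The range of $\zeta$ in it has dimension $\dim H_\pi\leq N$. Hence, $W\otimes_\pi H_\pi\neq0$ for every $\pi$, and $W$ is full.
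\end{proof}

\section{The Inductive Limit}\label{sec:limit}

\begin{defn}
A \emph{model} is a pair $(A,r)$, where $A$ is a non-zero, separable, unital, RFD, type I C*-algebra with $K_0(A)$ finitely generated, and $r:V(A)\to S$ is a homomorphism. Writing $r_*:K_0(A)\to G$ for the induced map, we require the following.
\begin{itemize}
\item[(M1)] $r(p)\neq0$ whenever $p\neq0$, and $r(V(A))$ lies in a finitely generated submonoid of $S$.
\item[(M2)] The rank functionals generate $\Hom(K_0(A),\Z)$, and finitely many of them control $r_*$.
\item[(M3)] $r_*$ is injective on the torsion subgroup of $K_0(A)$, and every torsion element is the image of the Bott class under a $*$-homomorphism $C_0(\R^2)\to M_l(A)$, for some $l$.
\end{itemize}
A \emph{morphism} of models is an injective $*$-homomorphism, not necessarily unital, that is compatible with the maps to $S$.
\end{defn}

For $0\neq x\in S$, the algebra $\C$ with $r(1)=x$ is a model, and its direct sum with any model is again a model. The classes coming from $C_0(\R^2)$ as in (M3) always form a subgroup, since one may take direct sums and reverse the orientation of $\R^2$.

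\subsection{Imposing a Relation}

\begin{prop}\label{prop:step}
Let $(A,r)$ be a model, let $0\neq a_0\in A$, and let $P,Q$ be non-zero projections over $A$ with $r(P)=r(Q)$. Put $g=[P]-[Q]$. Suppose that either $g=0$, or $\chi(g)=1$ for some $\chi\in\Hom(K_0(A),\Z)$. Then there is a morphism $\varphi:(A,r)\to(A',r')$ such that $\varphi(P)\sim\varphi(Q)$, the element $\varphi(a_0)$ is full in $A'$, and $\varphi_*$ is a surjection on $K_0$ with kernel $\Z g$.
\end{prop}
\begin{proof}
\emph{Step 1: Choice of data.} Suppose $g\neq0$. The values of the rank functionals at $g$ form a submonoid of $\Z$. It contains both signs by Lemma \ref{lem:cones} and generates $\Z$ by (M2), so it is all of $\Z$. Choose finite dimensional representations with $\rho_{1*}(g)=1$ and $\rho_{2*}(g)=-1$. If $g=0$, start instead with $\rho_1=\rho_2=0$.

In both cases, every finite dimensional representation is contained in one whose rank functional vanishes on $g$. Adding one of these to $\rho_2$, we arrange that $\rho=\rho_1\oplus\rho_2$ satisfies
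\[
\rho_*(g)=0,\qquad\rho(a_0)\neq0,\qquad\rho(P)\neq0.
\]
Let $d=\dim\rho$ and $m=1+\rho_*(P)$. Put $u=P\oplus1_A^l$ and $u'=Q\oplus1_A^l$ with $l\geq1$. If $g=0$, take $l$ so large that $u\sim u'$.

Let $h:\Gamma=K_0(A)/\Z g\to G$ be induced by $r_*$. By Lemma \ref{lem:cones}, with $e=[1_A]$ in part (2), there is a finite set $\Lambda$ of finite dimensional representations whose rank functionals vanish on $g$ and control $h$. Moreover, $\rho\in\Lambda$ and each member of $\Lambda$ contains $\rho$. Apply Lemma \ref{lem:stable} to obtain $S_1\supset r(V(A))$ and $E\subset C(\Lambda)$. Choose $N\geq1$ with
\begin{equation}\label{eqn:N}
N\geq2(1+m)\rho_*(x)\quad\text{for all }x\in E.
\end{equation}

Let $Z$ be the dimension drop algebra $Z_{N+1,N+2}$ of \cite{jiangsu}. It is RFD, $V(Z)=\N[1_Z]$, and its irreducible representations have dimensions $N+1$, $N+2$ and $(N+1)(N+2)$. Put $D=A\oplus Z$, and extend $r$ by $r(1_Z)=r(u)$, so that $r(V(D))\subset S_1$. We apply Section \ref{sec:defect} to the two pairs $(P,Q)$ and $(u,1_Z)$. Any finite dimensional representation of $D$ can be balanced: first add copies of $\rho_1$ or $\rho_2$, then many copies of $\rho$, and then representations of $Z$ of dimensions $N+1$ and $N+2$.

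We obtain an algebra $B$, with a unitary $v:P\to Q$, such that $B(u,u)$ contains a unital copy of $Z$. Form $\cD$, $\cE_y$ and $\zeta$ as in Subsection \ref{subsec:modules}. By Lemma \ref{lem:modules}, the module $W=(1-\zeta\zeta^*)\cE_u$ is full.

\emph{Step 2: A type I algebra acting on $\cE$.} Define
\[
\theta(a)=a\oplus(\rho_1(a)\otimes u')\oplus(\rho_2(a)\otimes u),\qquad a\in A.
\]
Then $\theta(P)\sim\theta(Q)$ over $A$. If $g=0$, this holds because $P\oplus u\sim Q\oplus u$. If $g\neq0$, then up to equivalence the two projections are $P\oplus u'$ and $Q\oplus u$, together with a common summand. Fix a unitary $w_1:\theta(P)\to\theta(Q)$ over $A$, and a scalar unitary $w_0:\rho(P)\to\rho(Q)$.

Over $B$, we identify $u'$ with $u$ using $v\oplus1$. Then $\theta(a)=a\oplus(\rho(a)\otimes u)$, and we have a second unitary $v_1=v\oplus(w_0\otimes u):\theta(P)\to\theta(Q)$. Put $\beta=w_1^*v_1$. Over $B$, the projection $\theta(P)$ is equivalent to a subprojection of $u^m$. So there is a unitary $\alpha\in B(u^m,u^m)$ of the form $\beta\oplus1$. Put
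\[
R=R_1\oplus R_2,\qquad R_1=A(\theta(1),\theta(1)),\qquad R_2=M_d(\C)\otimes C(\T),
\]
and define $\sigma:A\to R$ by $\sigma(a)=(\theta(a),\rho(a)\otimes1)$. Let $y_0=\theta(1)\oplus u^{md}$. Define $\tau:R\to B(y_0,y_0)$ to be the inclusion on $R_1$ and, on $R_2$, to send the coordinate function $z\in C(\T)$ to $\alpha$. With the above identification,
\[
\tau\sigma(a)=a\oplus(\rho(a)\otimes u^{1+m}).
\]
Let $\cE=\cE_{y_0}$. Let $j:\C^d\otimes\cD^{1+m}\to\cE$ be the isometry $1\otimes\zeta^{1+m}$ into the second summand, so that $\tau\sigma(a)j=j(\rho(a)\otimes1)$. The module $\cE'=(1-jj^*)\cE$ has a direct summand $\C^d\otimes W^{1+m}$, on which $\tau\sigma(a)$ acts as $\rho(a)\otimes1$. In particular, $\cE'$ is full.

\emph{Step 3: The first pullback.} Let $A_1$ consist of all $(b,f,F)\in R\oplus M_d(\C)\oplus C([0,1],\cL(\cE))$ such that
\begin{gather*}
F(0)=\tau(b),\qquad F(t)-\tau(b)\in\cK(\cE)\text{ for all }t,\\
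F(1)j=j(f\otimes1),\qquad j^*F(1)=(f\otimes1)j^*.
\end{gather*}
Define $\varphi_1:A\to A_1$ by $\varphi_1(a)=(\sigma(a),\rho(a),\tau\sigma(a))$, with a constant path in the last place. Since $jj^*$ is compact, the map $A_1\to R\oplus M_d(\C)$ is surjective. Its kernel is
\[
I=\{F\in C([0,1],\cK(\cE)):F(0)=0,\ F(1)\in\cK(\cE')\}.
\]
This is the mapping cone of the inclusion of a full corner, so $K_*(I)=0$ by \cite{brown}. Therefore
\[
K_0(A_1)\cong K_0(R_1)\oplus K_0(R_2)\oplus\Z\cong K_0(A)\oplus\Z\oplus\Z.
\]
By Lemma \ref{lem:modules}, $A_1$ is separable, RFD and of type I.

The element $\varphi_1(a_0)$ is full. It is full in $R\oplus M_d(\C)$, because $\rho(a_0)\neq0$ and $u,u'$ are full over $A$. Every irreducible representation that is non-zero on $I$ acts on $\cE\otimes_\pi H_\pi$ or on $\cE'\otimes_\pi H_\pi$, for some irreducible representation $\pi$ of $\cD$. There $\varphi_1(a_0)$ is non-zero on $\C^d\otimes W\otimes_\pi H_\pi$.

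Next we show that $\varphi_1(P)\sim\varphi_1(Q)$. Choose a rank one projection $e_0\leq\rho(P)$, and put
\[
w=\big(w_1,\ w_0(ze_0+\rho(P)-e_0)\big):\sigma(P)\to\sigma(Q).
\]
Let $\widehat v=v\oplus(w_0\otimes u^{1+m})$. Then $\widehat v^*\tau(w)$ has the form $\beta^*\oplus\beta\oplus1$. So $\tau(w)$ is homotopic to $\widehat v$ through unitaries $\tau\sigma(P)\to\tau\sigma(Q)$ over $B$. Consequently, $\tau(w)j$ and $\widehat vj=j(w_0\otimes1)$ are joined by a path of partial isometries, with source $\rho(P)\otimes1$ and range in $\cE_{\tau\sigma(Q)}$. These partial isometries are compact. Hence, there is a path of unitaries $U_t\in1+\cK(\cE_{\tau\sigma(Q)})$ with
\[
U_0=1,\qquad U_1\tau(w)j=j(w_0\otimes1).
\]
The triple $(w,w_0,t\mapsto U_t\tau(w))$ is then a unitary $\varphi_1(P)\to\varphi_1(Q)$ over $A_1$.

\emph{Step 4: The second pullback.} Put
\[
A_2=A_1\oplus\bigoplus_{\lambda\in\Lambda\setminus\{\rho\}}M_{\dim\lambda}(\C),\qquad\varphi_2=\big(\varphi_1,(\lambda)_\lambda\big).
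\]
Write $f_\lambda$ for the representation of $A_2$ given by the $\lambda$-coordinate, with $f_\rho=f$. A finite dimensional representation $\lambda$ of $A$ also gives a representation $\widetilde\lambda$ of $A_2$, through $R_1$. It satisfies
\[
\widetilde\lambda\varphi_2\cong\lambda\oplus\rho_1^{\oplus\lambda_*(u')}\oplus\rho_2^{\oplus\lambda_*(u)}.
\]
Let $\mathrm{ev}$ be evaluation of the $R_2$-coordinate at $1\in\T$. Consider the following pairs $(\pi_i,\pi_i')$ of representations of $A_2$:
\[
(\mathrm{ev},f),\qquad\big(\widetilde\lambda,\ f_\lambda\oplus f^{\oplus\lambda_*(u)}\big)\text{ for }\lambda\in\Lambda,\qquad\big(\widetilde{\rho_1},\ f^{\oplus\rho_{1*}(u)}\big)\text{ if }g\neq0.
\]
In each pair the two restrictions to $A$ are unitarily equivalent. For the last pair this uses $\rho_{1*}(u)=\rho_{1*}(u')+1$. After conjugating, we may assume that $\pi_i\varphi_2=\pi_i'\varphi_2$. Define
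\[
A'=\big\{(b,(\gamma_i)):b\in A_2,\ \gamma_i\in C([0,1],M_{\dim\pi_i}(\C)),\ \gamma_i(0)=\pi_i(b),\ \gamma_i(1)=\pi_i'(b)\big\}.
\]
Let $\varphi:A\to A'$ be given by $\varphi_2$ and constant paths. The algebra $A'$ is separable, unital, RFD and of type I, and $\varphi$ is injective. Every $\lambda\in\Lambda$ and every $\pi_i\varphi_2$ contains $\rho$, so $\varphi(a_0)$ is full. We have $\varphi_2(P)\sim\varphi_2(Q)$, because each $\lambda\in\Lambda$ has rank functional vanishing on $g$. Since unitary groups of matrix algebras are connected, this equivalence lifts to $A'$.

By the six term exact sequence, $K_0(A')$ is the subgroup of $K_0(A_2)$ on which $\pi_{i*}=\pi_{i*}'$ for all $i$. For a class in $K_0(A_2)$, let $k$ be its $f$-rank, and write its $R_1$-component as $x+k[u]$ with $x\in K_0(A)$. The equations say that the $R_2$-component has rank $k$, that the $f_\lambda$-rank is $\lambda_*(x)$ for each $\lambda\in\Lambda$, and that $\rho_{1*}(x)=0$. In particular, $k=\rho_*(x)$. Thus $x$ defines an isomorphism
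\[
K_0(A')\cong\ker\rho_{1*}\cong\Gamma.
\]
For a projection $p$ over $A$, the class of $\varphi(p)$ has $x=[p]-\rho_{1*}(p)g$. So $\varphi_*$ is the quotient map onto $\Gamma$. Moreover, the class of any projection over $A'$ lies in $C(\Lambda)$.

\emph{Step 5: Extending $r$.} Let $p$ be a projection over $A'$, with class $x\in\Gamma$ and $A_1$-component $(b,f,F)$. Put $k=\rho_*(x)$, and call $p$ \emph{small} if $2(1+m)k\leq N$.

Write $b=(b_1,b_2)$. Vector bundles over $\T$ are trivial, so $y=\tau(b)$ is equivalent to $b_1\oplus u^{mk}$, and is therefore induced. Choose a norm continuous path of unitaries with $U_0=1$ and $F(t)=U_tyU_t^*$. Identify the range of $f$ with $\C^k$. The restriction of $U_1^*j$ to the range of $f\otimes1$ is then an isometry
\[
z_p:\cD^{(1+m)k}\to\cE_y.
\]
If $p$ is small, put $\ell(p)=\ell(z_p)\in S_1$.

This depends only on the equivalence class of $p$. Indeed, let $(\bar b,\bar f,\bar F)$ be the $A_1$-component of a unitary $p\to p'$, and let $U_t'$ be a path chosen for $p'$. Then $t\mapsto U_t'^*\bar F(t)U_tz_p$ is a path of isometries from $\tau(\bar b)z_p$ to the composite of $z_{p'}$ with a scalar unitary. So $\ell(z_p)=\ell(z_{p'})$ by Corollary \ref{cor:modules}. The same corollary shows that $\ell(p\oplus p')=\ell(p)+\ell(p')$ if $p\oplus p'$ is small, and that
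\[
[\ell(p)]=r_*(b_1)+mk\,r_*(u)-(1+m)k\,r_*(u)=h(x).
\]
If $p=\varphi(p_0)$ is small, then $z_p$ is $\zeta^{(1+m)k}$ followed by the inclusion $u^{(1+m)k}\to p_0\oplus u^{(1+m)k}$. Hence, $\ell(p)=r(p_0)$.

Now define
\[
r'(p)=\begin{cases}\ell(p)&:\text{ if $p$ is small,}\\\text{the unique element of $S_1$ of class $h(x)$}&:\text{ if }x\notin E.\end{cases}
\]
By \eqref{eqn:N} one of the two cases always applies, and by uniqueness they agree when both do. If the class of $p\oplus p'$ is not in $E$, then $r'(p\oplus p')=r'(p)+r'(p')$ by uniqueness. Otherwise $p\oplus p'$, $p$ and $p'$ are all small, and additivity was proved above. The same two cases give $r'\circ\varphi=r$. Also, $r'_*=h$.

It remains to check that $(A',r')$ is a model. Suppose $r'(p)=0$. Then $x$ is torsion, since $\Lambda$ controls $h$. So all the $f_\lambda$-ranks of $p$ vanish, and $b_2=0$. The class of $b_1$ in $K_0(A)$ is torsion, so $b_1=0$ by (M1). Thus all the paths of projections making up $p$ start at zero, and $p=0$. This proves (M1).

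Any functional on $\Gamma$ is a difference of two rank functionals of $A$, and by adding a common representation we may assume that both vanish on $g$. For such a $\lambda$, we have $\lambda_*=\widetilde\lambda_*-\lambda_*(u)f_*$ on $K_0(A')$. Since the representations $f_\lambda$ control $h$, this proves (M2). Finally, $\Z g$ is a free direct summand of $K_0(A)$. So $\varphi_*$ is an isomorphism on torsion subgroups, which gives (M3).
\end{proof}

\subsection{Adjoining Torsion}

\begin{prop}\label{prop:torsion}
Let $(A,r)$ be a model and $t\in G$ a torsion element. There is a morphism $(A,r)\to(A',r')$ such that $t$ is the image of a torsion element of $K_0(A')$, and $r'_*(K_0(A'))=r_*(K_0(A))+\Z t$.
\end{prop}
\begin{proof}
Let $n$ be the order of $t$ modulo the image of the torsion subgroup of $K_0(A)$. We may assume that $n\geq2$. Write $nt=r_*(t_0)$ with $t_0$ torsion. By (M3), $t_0$ is represented by a $*$-homomorphism $\phi:C_0(\D\setminus\T)\to M_l(A)$, where $\D$ is the closed unit disk. Let $H\subset A^l$ be the closure of $\phi(C_0(\D\setminus\T))A^l$. Then $\phi$ extends to a unital map $\overline\phi:C(\D)\to\cL(H)$, which sends $C_0(\D\setminus\T)$ into $\cK(H)$.

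Let $Y$ be obtained by attaching a disk to $\T$ by a map of degree $n$. For $f\in C(Y)$, let $\widetilde f\in C(\D)$ be any extension of $f|_\T$. Put
\[
A'=\{(f,b)\in C(Y)\oplus\cL(A\oplus H):b-(0\oplus\overline\phi(\widetilde f))\in\cK(A\oplus H)\}.
\]
Embed $A$ as the full corner $\cK(A)$ of $\cK(A\oplus H)$. There is an exact sequence
\[
0\to C_0(Y\setminus\T)\oplus\cK(A\oplus H)\to A'\to C(\T)\to0,
\]
so $A'$ is separable, unital and of type I. A finite dimensional representation $\lambda$ of $A$ induces a finite dimensional representation $\lambda^\#$ of $A'$ on $(A\oplus H)\otimes_\lambda\C^{\dim\lambda}$. Together with the points of $Y$, these show that $A'$ is RFD.

By naturality of the index map, its image is generated by $(n\beta,-t_0)$, for a suitable generator $\beta$ of $K_0(C_0(Y\setminus\T))$. Hence,
\[
K_0(A')=\frac{K_0(A)\oplus\Z\beta}{\Z(n\beta-t_0)}\oplus\Z e,\qquad e=[(1,0\oplus1_H)].
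\]
On a class $x+i\beta+je$, evaluation at a point of $Y$ has rank $j$. The representation $\lambda^\#$ has rank $\lambda_*(x)+j\lambda^\#_*(e)$, where $0\leq\lambda^\#_*(e)\leq l\dim\lambda$. These functionals generate $\Hom(K_0(A'),\Z)$.

Let $\Lambda$ be a finite set of non-zero representations controlling $r_*$. If $j\geq0$ and $\lambda^\#_*(x+i\beta+je)\geq0$ for all $\lambda\in\Lambda$, then
\begin{equation}\label{eqn:shift}
x+jl[1_A]\in C(\Lambda).
\end{equation}
Apply Lemma \ref{lem:stable} to the map $K_0(A)\oplus\Z t\to G$, $(x,t')\mapsto r_*(x)+t'$, which is controlled by $\Lambda$. We obtain $S_1\supset r(V(A))$ and a finite set $E$. Choose $J\geq1$ such that no element of $E$ has its first coordinate in $J[1_A]+C(\Lambda)$. Define $h:K_0(A')\to G$ by
\[
h(x+i\beta+je)=r_*\big(x+j(l+J)[1_A]\big)+it.
\]
By \eqref{eqn:shift}, $h$ is controlled by the point evaluation and the $\lambda^\#$ for $\lambda\in\Lambda$.

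Let $p$ be a projection over $A'$, of rank $j$ on the connected space $Y$. If $j=0$, then $p$ is a projection over $\cK(A\oplus H)$, and we define $r'(p)$ using $V(\cK(A\oplus H))=V(A)$. If $j\geq1$, then by \eqref{eqn:shift} and the choice of $J$, exactly one element of $S_1$ has class $h([p])$. We let $r'(p)$ be this element, which is non-zero. By uniqueness $r'$ is additive, and $r'_*=h$. This gives (M1) and (M2).

The torsion elements of $K_0(A')$ are the classes $x+i\beta$ with $x$ torsion and $0\leq i<n$. By the choice of $n$, the map $h$ is injective on them. Since $\beta$ comes from $C_0(Y\setminus\T)\cong C_0(\R^2)$, (M3) holds. Finally, $h(\beta)=t$, and the image of $h$ is as claimed.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{lemma}\label{lem:identify}
Let $(A,r)$ be a model, and let $P,Q$ be projections over $A$ with $r(P)=r(Q)$. There is a morphism of models under which $P$ and $Q$ become equivalent.
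\end{lemma}
\begin{proof}
By (M1) we may assume that $P$ and $Q$ are non-zero. The image of $r_*$ is finitely generated. After finitely many applications of Proposition \ref{prop:torsion}, which do not change this image, we may assume that $r_*$ maps the torsion subgroup of $K_0(A)$ isomorphically onto the torsion subgroup of the image. Then $\ker r_*$ is free, and maps isomorphically onto a direct summand of $K_0(A)$ modulo torsion.

If $\ker r_*\neq0$, let $g$ be an element of a basis for it. Then $\chi(g)=1$ for some $\chi\in\Hom(K_0(A),\Z)$. Write $g=[P_0]-[Q_0]$. We have $r(P_0)+z=r(Q_0)+z$ for some $z\in S$, and $z\leq r(1_A^l)$ for some $l\geq 1$. Adding $1_A^l$ to both projections, we may assume that $r(P_0)=r(Q_0)$. Proposition \ref{prop:step} now replaces $K_0(A)$ by $K_0(A)/\Z g$, and the condition on torsion is preserved.

After finitely many such steps, $r_*$ is injective. Then $[P]=[Q]$, and a last application of Proposition \ref{prop:step} completes the proof.
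\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $A$ is simple, separable, unital and stably finite, it is standard that $V(A)$ has the four stated properties.

For the converse, we construct a sequence of models $(A_i,r_i)$ and morphisms, starting from $A_1=\C$ with $r_1(1)=e$. When $A_i$ has been constructed, fix a countable set $\Omega_i$ of non-zero elements that meets every non-zero ideal of $A_i$. For instance, take the non-zero elements $(a-\epsilon)_+$, with $\epsilon>0$ rational and $a$ in a countable dense set of positive elements. There are three kinds of task.
\begin{itemize}
\item Given $0\neq x\in S$, add a direct summand $\C$ whose unit is sent to $x$.
\item Given two elements of $V(A_i)$ with the same image in $S$, identify them using Lemma \ref{lem:identify}.
\item Given $a_0\in\Omega_i$, make its image full, using Proposition \ref{prop:step} with $P=Q=1$.
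\end{itemize}
Each stage gives rise to countably many tasks. So we can arrange that every task is carried out at infinitely many later stages.

Let $A_\infty=\lim A_i$. Since $V$ is continuous, the first two kinds of task make the induced map $V(A_\infty)\to S$ an isomorphism. A non-zero ideal of $A_\infty$ meets some $A_i$ non-trivially, so it contains an element of $\Omega_i$. It then contains $A_j$ for infinitely many $j$. Hence, $A_\infty$ is simple.

Let $p$ be the unit of $A_1$, and put $A=pA_\infty p$. Then $A$ is simple, separable and unital, and $(V(A),[1_A])\cong(S,e)$. It is stably finite because $S$ is. It is the inductive limit of the RFD type I algebras $pA_ip$, so it is nuclear and satisfies the UCT \cite{rs}.
\end{proof}

\section{Examples and Calculations}

\subsection{Ordered $K_0$-groups}

\begin{proof}[Proof of Theorem \ref{thm:k0}]
The positive cone of a countable simple ordered group is countable, conical, simple and cancellative, and hence stably finite. Its Grothendieck group is the given group. Apply Theorem \ref{thm:main}.
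\end{proof}

\begin{ex}
Every non-zero submonoid of $\N$ is $V(A)$ for a simple, separable, unital, nuclear C*-algebra $A$. This includes the cones in $\Z$ obtained in \cite{ev} and \cite{toms1}.
\end{ex}

\subsection{General Stable Rank}

\begin{proof}[Proof of Theorem \ref{thm:gsr}]
For $n\geq1$, let $Y_n$ be a set of cardinality $\kappa_{n+1}$, with a base point $e_n$. Put
\[
S=\{0\}\sqcup\bigsqcup_{n\geq1}Y_n,\qquad x+y=e_{n+n'}\quad\text{for }x\in Y_n,\ y\in Y_{n'}.
\]
This monoid is countable, conical, simple and stably finite. Let $A$ realize $(S,e_1)$. Two vectors in $Lg_m(A)$ lie in the same $GL_m(A)$-orbit if and only if their cokernels are isomorphic. The cokernels that occur are the solutions of $x+e_1=me_1$ in $S$. For $m\geq2$, these are exactly the elements of $Y_{m-1}$, so there are $\kappa_m$ orbits.

For a finite algebra, $GL_1(A)=Lg_1(A)$, so the value $gsr(A)=2$ cannot occur. All other values are obtained by choosing the $\kappa_m$ suitably.
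\end{proof}

For the topological stable rank, Rieffel \cite[Theorem 6.1]{rieffel} gave an exact formula for the rank of $M_n(A)$ in terms of that of $A$. For the general stable rank, one has the corresponding inequality
\[
gsr(M_n(A))\leq\left\lceil\frac{gsr(A)-1}{n}\right\rceil+1
\]
(see \cite{nica}). The two sides can be as far apart as possible, even for simple nuclear algebras.

\begin{ex}
In the construction above, the orbits of $GL_m(M_n(A))$ on $Lg_m(M_n(A))$ correspond to the elements of $Y_{n(m-1)}$, for $m\geq2$. Let $Y_j$ have two elements for odd $j$, and one element for even $j$. Then
\[
gsr(M_n(A))=\begin{cases}+\infty&:\text{ if $n$ is odd,}\\1&:\text{ if $n$ is even.}\end{cases}
\]
\end{ex}

\begin{rem}
Stable finiteness is used in an essential way, through the finite dimensional representation $\rho$ in Proposition \ref{prop:step}. We do not know whether every countable simple conical monoid that is not stably finite is realized by a simple nuclear C*-algebra, although R\o rdam's example \cite{rordam} shows that such algebras can have both finite and infinite projections. We also do not know whether the algebras in Theorem \ref{thm:main} can be chosen to be approximately subhomogeneous, and we have made no attempt to prescribe $K_1$ or the traces.
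\end{rem}

\end{document}
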